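# Fontaine operators and classicality of overconvergent Hilbert modular forms of arbitrary slope

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $F\neq\mathbb Q$ be a totally real field and $p$ any prime. Consider an overconvergent Hilbert eigenform of cohomological weight whose Galois representation is strongly irreducible. We prove that it is classical in the direction of an embedding $\tau$ of $F$ if and only if the representation is de Rham at $\tau$. The level is arbitrary and the slope may be infinite. We also show that the form lies in the image of the theta operators of all the other directions, which gives back the slope bound of Tian and Xiao for such forms.

## 1. Introduction

Coleman [Co] showed that overconvergent elliptic eigenforms of small slope are classical. Let $F$ be a totally real field of degree $g\geq2$. Let $\Sigma$ be its set of $p$-adic embeddings, and $\Sigma_{\mathfrak p}$ the subset inducing a prime $\mathfrak p\mid p$. Fix a weight $(k,w)$ with $k_\sigma\geq2$ and $k_\sigma\equiv w\pmod 2$. For $p$ unramified, Tian and Xiao [TX] proved that a cuspidal overconvergent eigenform of this weight is classical if its $U_{\mathfrak p}$-eigenvalues satisfy
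$$\mathrm{val}_p(\lambda_{\mathfrak p})<\sum_{\sigma\in\Sigma_{\mathfrak p}}\frac{w-k_\sigma}{2}+\min_{\sigma\in\Sigma_{\mathfrak p}}(k_\sigma-1).$$
Ramified primes were treated by Bijakowski [Bi] and by Boxer–Pilloni [BP].

A slope bound is only a sufficient condition. Over $\mathbb Q$, criteria in terms of the Galois representation are due to Kisin [Ki] in finite slope and to Pan [Pa2] in general; see also [Ji1]. Jiang [Ji3, Ji4] recently proved that an eigensystem in the middle completed cohomology of Hilbert modular varieties is classical if its Galois representation is irreducible, regular, and de Rham at every embedding.

For $F\neq\mathbb Q$, the de Rham property splits into $g$ conditions. Breuil [Br] introduced a matching notion of $I$-classical form for $I\subseteq\Sigma$. Hsu [Hs] proved a small slope criterion for it, and asked whether $I$-classicality is equivalent to the de Rham property at the embeddings in $I$. Families of such forms are studied by Ding [Di] and by Dimitrov–Hsu [DH]. These works concern finite slope. In this paper we prove such an equivalence with no hypothesis on the $U_{\mathfrak p}$-operators.

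In infinite slope, partial classicality is naturally defined at infinite level. Let $(z_\sigma):X\to\prod_{\sigma}\mathbb P^1$ be the Hodge–Tate period map, and put
$$X_I=\{z_\sigma=\infty\text{ for all }\sigma\notin I\}.$$
An overconvergent form is a section of finite level defined near $X_\emptyset$. We call it *$I$-classical* if it extends to a section of finite level near $X_I$. Thus $\Sigma$-classical means classical. In Breuil's setting this condition implies his (§5.5).

Recall that $\rho$ is *strongly irreducible* if its restriction to every open subgroup is absolutely irreducible.

**Theorem 1.** *Let $p$ be any prime. Let $f\neq0$ be an overconvergent Hilbert modular form of weight $(k,w)$ and of any level, which is an eigenform for $T_v$ and $S_v$ for almost all $v$. Assume that its Galois representation $\rho$ is strongly irreducible. Then, for every $I\subseteq\Sigma$, the form $f$ is $I$-classical if and only if $\rho$ is $\tau$-de Rham for all $\tau\in I$.*

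The form may be killed by the $U_{\mathfrak p}$, and it need not be an eigenvector for them. Both implications hold for all $k_\tau\geq2$, including $k_\tau=2$. For $I=\Sigma$, the conclusion is that $f$ itself is classical, and not only its eigensystem.

For $J\subseteq\Sigma$, let $s_Jk$ be obtained by replacing $k_\sigma$ with $2-k_\sigma$ for $\sigma\in J$. Let $\Theta_J$ be the theta operator from weight $(s_Jk,w)$ to weight $(k,w)$.

**Theorem 2.** *In Theorem 1, let $J$ be the set of embeddings at which $\rho$ is not de Rham. Then $f=\Theta_Jf'$ for a unique overconvergent form $f'$ of weight $(s_Jk,w)$ with the same eigenvalues.*

**Corollary 3.** *In Theorem 1, suppose that $U_{\mathfrak p}f=\lambda_{\mathfrak p}f$ for one prime $\mathfrak p$, of ramification index $e_{\mathfrak p}$. If $\tau\in\Sigma_{\mathfrak p}$ and*
$$e_{\mathfrak p}\,\mathrm{val}_p(\lambda_{\mathfrak p})<\sum_{\sigma\in\Sigma_{\mathfrak p}}\frac{w-k_\sigma}{2}+k_\tau-1,$$
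*then $\rho$ is $\tau$-de Rham and $f$ is $\{\tau\}$-classical. If this holds for all $\mathfrak p$ and $\tau$, then $f$ is classical.*

We do not treat partial weight one, or representations that are not strongly irreducible. In finite slope, the latter belong to Eisenstein series and CM forms.

Here is the idea of the proof. The form $f$ defines a highest weight vector $v(f)$ in completed cohomology, as in the work of Howe [Ho] and Pan [Pa1] on modular curves; see also [BCGP]. It is $\{\tau\}$-classical exactly when $v(f)$ is killed by a certain power $c_\tau$ of the lowering operator at $\tau$. Take $J$ maximal such that $\prod_{\tau\in J}c_\tau v(f)\neq0$. The partial Sen operators of Jiang and Pan [JP] let us move this vector to another Hodge–Tate component, where it comes from a form of weight $(s_Jk,w)$. Uniqueness of the Kirillov model identifies that form with a multiple of $\Theta_J^{-1}f$.

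It remains to determine $J$. We compute the last nonzero power of the Fontaine operator in two ways: from $\rho$, and from Jiang's geometric formula [Ji4, Theorem 1.3]. That formula is our main external input. We do not use Jiang's classicality theorem, and we make no hypothesis on the residual representation.

### Structure of the paper

Section 2 introduces overconvergent forms at infinite level. Section 3 shows that $\rho$ does not contribute to completed cohomology below degree $g$, and describes its contribution in degree $g$. Section 4 constructs the highest weight vectors. Section 5 proves the theorems.

### Notation

Let $C=\mathbb C_p$, and let $L\subset C$ be a large finite Galois extension of $\mathbb Q_p$. Fix a strongly irreducible $\rho:\mathrm{Gal}_F\to\mathrm{GL}_2(L)$. Fix a finite set $\mathsf S$ of rational primes containing $p$ and the primes where $F$, $\rho$ or $f$ ramifies.

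Put $\mathbb T=L[T_v,S_v^{\pm1}:v\nmid\mathsf S]$. Let $\mathfrak m\subset\mathbb T$ be the maximal ideal modulo which $x^2-T_vx+\mathrm N(v)S_v$ is the characteristic polynomial of $\rho(\mathrm{Frob}_v)$. Weights and Hecke operators are normalized as in [TX]. The integer $w$ is fixed and omitted from the notation.

Let $\Gamma$ be the absolute Galois group of the normal closure of $F$, so that $\mathrm{Gal}_L\subset\Gamma$. Each $\sigma\in\Sigma$ embeds $\Gamma$ in $\mathrm{Gal}_F$, and $\rho_\sigma$ denotes the resulting restriction of $\rho$. We say that $\rho$ is *$\sigma$-de Rham* if $(\rho_\sigma\otimes_LB_{\mathrm{dR}})^{\mathrm{Gal}_L}$ has dimension $2$.

Put $G=\mathrm{Res}_{F/\mathbb Q}\mathrm{GL}_2$, with Lie algebra $\mathfrak g$ and upper triangular Borel subgroup $B$. The standard basis of the $\sigma$-th copy of $\mathfrak{sl}_2$ is $u^+_\sigma,h_\sigma,u^-_\sigma$, and $\mathfrak n$ is the span of the $u_\sigma^+$. For commuting operators $a_\sigma$, we write $a_J=\prod_{\sigma\in J}a_\sigma$.

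## 2. Preliminaries on Overconvergent Hilbert Modular Forms

### 2.1. Infinite level

Let $Y_K$ be the Hilbert modular variety of neat level $K$. Let $X$ be the inverse limit of the adic toroidal compactifications of the $Y_K$ over $C$, taken over all levels and cone decompositions. We regard it as a topological space with an action of $G(\mathbb A_f)$.

Sheaves defined for a fixed tame level and cone decomposition give sheaves on $X$ by passage to the colimit. For such a sheaf, $H^i(\mathcal F)$ denotes the invariants in $H^i(X,\mathcal F)$ of the maximal compact subgroup away from $\mathsf S$. This is a $\mathbb T$-module. Taking these invariants is exact, since the action is smooth.

For any $k'\in\mathbb Z^\Sigma$ with $k'_\sigma\equiv w\pmod2$, let $\omega^{k'}$ be the sheaf of modular forms of weight $(k',w)$ and finite level. The Hodge–Tate period map $\pi_{\mathrm{HT}}:X\to\mathcal{F}\ell=\prod_\sigma\mathbb P^1$ comes with equivariant isomorphisms [BP, RC]
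$$\omega^{k'}\otimes\widehat{\mathcal O}\cong\pi_{\mathrm{HT}}^*\mathcal O(k').\tag{2.1}$$
Here and below we suppress Tate twists.

Choose coordinates $z_\sigma$ such that $B$ fixes $\infty$, and view $\mathcal O(j)$ as $\mathcal O(j\cdot\infty)$. In each variable,
$$u^+z^n=nz^{n-1},\qquad hz^n=(j-2n)z^n,\qquad u^-z^n=(j-n)z^{n+1}.\tag{2.2}$$

### 2.2. Overconvergent forms

The space of overconvergent forms is
$$M^\dagger_{k'}=H^0(\omega^{k'}|_{X_\emptyset}).$$
It is a smooth representation of $B(\mathbb Q_p)$, and of $G(\mathbb Q_\ell)$ for $\ell\in\mathsf S\setminus\{p\}$.

The set $X_\emptyset$ is the closure of the part of the ordinary locus where the first basis vector of the Tate module spans the multiplicative part. So $M^\dagger_{k'}$ contains the overconvergent forms of [TX]. A form is $I$-classical if it comes from $H^0(\omega^{k'}|_{X_I})$.

The dual BGG complex [TX, §2] gives commuting, equivariant differential operators $\Theta_\sigma:\omega^{s_Jk}\to\omega^{s_{J-\{\sigma\}}k}$ for $\sigma\in J$. Their construction in characteristic zero does not involve $p$. Up to a nonzero constant, $\Theta_\sigma$ multiplies the coefficient of $q^\xi$ by $\sigma(\xi)^{k_\sigma-1}$.

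Put $F_{\mathsf S}=\prod_{v\mid\mathsf S}F_v$, and let $P\subset\mathrm{GL}_2(F_{\mathsf S})$ be the subgroup of matrices with last row $(0,1)$.

**Lemma 2.3.**

1. *$\Theta_J$ is injective on $M^\dagger_{s_Jk}[\mathfrak m]$.*
2. *Every $P$-equivariant endomorphism of $M_k^\dagger[\mathfrak m]$ is a scalar.*

*Proof.* Fix a standard cusp in $X_\emptyset$. Its translates under $B(\mathbb A_f)$ meet all components of $X_\emptyset$. At Iwahori level this follows from the irreducibility of the ordinary locus in each component [DP], and the tower above that level is Galois under $B(\mathbb Z_p)$. Hence a form is determined by its $q$-expansions at these cusps.

The constant terms form a finite linear combination of algebraic Hecke characters of the diagonal torus. As $\rho$ is irreducible, they vanish on the $\mathfrak m$-torsion. This proves (1).

For $f\in M_k^\dagger[\mathfrak m]$ and a finite idele $a$, let $W_f(a)$ be the coefficient of $q^1$ in $\mathrm{diag}(a,1)f$. The centre acts by a character, so every Fourier coefficient is a multiple of a value of $W_f$. By the Hecke recursion away from $\mathsf S$, the locally constant function $W_f|_{F_{\mathsf S}^\times}$ determines $f$. For the unipotent matrix $n(b)$ we have $W_{n(b)f}(a)=\psi(ab)W_f(a)$, where $\psi$ is the standard additive character.

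It follows that $W_f(1)=0$ if and only if $\int_U\psi(-b)\,n(b)f\,db=0$ for some compact open subgroup $U\subset F_{\mathsf S}$. An equivariant endomorphism $e$ preserves this condition. So $W_{e(f)}(1)=cW_f(1)$ for a constant $c$. Translating by $\mathrm{diag}(a,1)$ gives $e=c$. ∎

## 3. Completed Cohomology of Hilbert Modular Varieties

### 3.1. A brief recall

Let $\widetilde H^i$ be Emerton's completed cohomology [Em] with coefficients in $L$, in the colimit over tame levels that are maximal outside $\mathsf S$. Topological constructions are made at each tame level. Let $\mathcal O^{\mathrm{la}}\subset\widehat{\mathcal O}$ be the subsheaf of $G(\mathbb Q_p)$-locally analytic sections.

We use the following results of Rodríguez Camargo [RC], which extend [Pa1]. See also [Pa3, §2.1] and [JP] for the Hilbert case.

* One has $H^i(\mathcal O^{\mathrm{la}})\cong\widetilde H^{i,\mathrm{la}}\widehat\otimes_LC$, and $\widetilde H^i=0$ for $i>g$.
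* Let $\mathfrak n^0\subset\mathfrak b^0\subset\mathfrak g\otimes\mathcal O_{\mathcal F\ell}$ be the tautological nilpotent and Borel subalgebras. Then $\mathfrak n^0$ kills $\mathcal O^{\mathrm{la}}$.
* The resulting *horizontal action* of $\mathfrak b^0/\mathfrak n^0$ gives commuting continuous operators $\eta_\sigma$. They commute with $G(\mathbb A_f)$ and with the semilinear action of $\mathrm{Gal}_L$. The square $\eta_\sigma^2$ is the Casimir operator at $\sigma$, normalized to be $(n+1)^2/4$ on $\mathrm{Sym}^n$.
* The Sen operator of $\widetilde H^{i,\mathrm{la}}$ is $\sum_\sigma\eta_\sigma$, up to adding a constant and a central element of $\mathfrak g$.

The next proposition uses the Goren–Oort strata at an auxiliary split prime. Caraiani and Tamiozzo [CT] used the geometry at such a prime to prove vanishing under a residual hypothesis. Partial Frobenius maps let us avoid that hypothesis.

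**Proposition 3.2.** *There is $\Delta\in\mathbb T\setminus\mathfrak m$ that kills $\widetilde H^i$ for all $i<g$.*

*Proof.* Let $\ell\notin\mathsf S$ split completely in $F$, and put
$$\Delta_\ell=\prod_{\mathfrak l\mid\ell}\bigl(T_{\mathfrak l}^2-(\ell+1)^2S_{\mathfrak l}\bigr).$$
We show that $\Delta_\ell$ kills $H^i(Y_K,\Lambda)$ for $i<g$, where $\Lambda=\mathbb Z/p^n$ and $K$ is maximal at $\ell$. The toroidal compactification has good reduction, so we may compute on the geometric special fibre $Y$ at $\ell$.

Let $Z_{\mathfrak l}\subset Y$ be the vanishing locus of the partial Hasse invariant at $\mathfrak l$, and let $Z=\bigcup Z_{\mathfrak l}$. This is a proper variety. By Poincaré duality, $H^i(Y,Z;\Lambda)$ is dual to $H^{2g-i}(Y^{*,\mathrm{ord}},t_!\Lambda)$. Here $Y^{*,\mathrm{ord}}$ is the ordinary locus of the minimal compactification, and $t$ is the inclusion of the complement of the cusps. Since $Y^{*,\mathrm{ord}}$ is affine, this group vanishes for $i<g$. Thus $H^i(Y,\Lambda)$ injects into $H^i(Z,\Lambda)$.

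The partial Frobenius $\varphi_{\mathfrak l}$ of [TX, §4] divides the abelian variety $A$ by the $\mathfrak l$-part of its Frobenius kernel. These maps commute and preserve all the strata. On $Z_{\mathfrak l}$ the group $A[\mathfrak l^\infty]$ is supersingular of height $2$, so $\varphi_{\mathfrak l}^2=S_{\mathfrak l}$ there. Filtering $Z$ by partial unions of the $Z_{\mathfrak l}$, we see that $\prod_{\mathfrak l}(\varphi_{\mathfrak l}^2-S_{\mathfrak l})$ kills $H^i(Z,\Lambda)$, hence also $H^i(Y,\Lambda)$.

On the latter group we have the Eichler–Shimura relation $\varphi_{\mathfrak l}^2-T_{\mathfrak l}\varphi_{\mathfrak l}+\ell S_{\mathfrak l}=0$ [Ne, Appendix]. It shows that $T_{\mathfrak l}^2-(\ell+1)^2S_{\mathfrak l}$ is a multiple of $\varphi_{\mathfrak l}^2-S_{\mathfrak l}$. This proves the claim.

It remains to choose $\ell$. Let $\epsilon$ be the cyclotomic character, and let $\mathcal G$ be the identity component of the Zariski closure of the image of $((\rho_\sigma)_\sigma,\epsilon)$. Its derived group surjects onto each $\mathrm{SL}(\rho_\sigma)$. So each function
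$$\mathrm{tr}(\rho_\sigma)^2/\det\rho_\sigma-(1+\epsilon)^2/\epsilon$$
is nonzero on the irreducible variety $\mathcal G$, and so is their product. The Chebotarev theorem gives $\ell$ with $\Delta_\ell\notin\mathfrak m$. ∎

### 3.3. Negligible modules

We call a $\mathbb T$-module *negligible* if a power of $\Delta$ kills it. A map with negligible kernel and cokernel has an inverse up to a power of $\Delta$. It is therefore bijective on $\mathfrak m$-torsion.

Let $\Pi\subset\widetilde H^{g,\mathrm{la}}[\mathfrak m]$ be the subspace with the infinitesimal character of weight $(k,w)$. The following is a form of the plectic structure of Jiang and Pan [JP]. The idea of constructing it from the $\eta_\sigma$ is theirs. We prove the statement that we need.

**Proposition 3.4.** *Assume $\Pi\neq0$. Then $\rho_\sigma\otimes_LC$ has Hodge–Tate weights $\frac{w-k_\sigma}2$ and $\frac{w+k_\sigma-2}2$, and there is an isomorphism*
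$$\Pi\cong\Bigl(\bigotimes_\sigma\rho_\sigma\Bigr)\otimes_L\Pi_0.$$
*Here $\Gamma$ acts on the first factor, while $\mathfrak g$ and $\mathrm{GL}_2(F_{\mathsf S})$ act on $\Pi_0$. The operator $\eta_\sigma$ is the traceless part $s_\sigma$ of the Sen operator of $\rho_\sigma$.*

*Proof.* Fix a neat tame level at which $\Pi\neq0$. Call a cohomological weight $(k',w)$ *generic* if the $2^g$ sums $\sum\pm(k'_\sigma-1)$ are distinct. Some nonzero polynomial $Q$ in the Casimir operators vanishes on all nongeneric weights.

*Step 1: density.* The centre acts on $\Pi$ by a character $\chi$. Choose an open subgroup $K_p=Z_0\times K_1$, with $Z_0$ central and $K_1\subset\mathrm{SL}_2(F\otimes\mathbb Q_p)$ uniform, so small that $\chi|_{Z_0}$ is algebraic. Let $\overline K_p$ be the Galois group of the tower above level $K_p$.

Completed cohomology is computed by a bounded complex $C^\bullet$ whose terms are finite sums of copies of $C(\overline K_p,L)$. These are injective admissible Banach representations, and $\mathbb T$ acts up to homotopy. The complex is exact above degree $g$, so the space $Z^g$ of cocycles is a direct summand of $C^g$. By Proposition 3.2, $\Delta^g$ is zero on $\tau_{<g}C^\bullet$ in the derived category. Hence $\Delta^g:\widetilde H^g\to\widetilde H^g$ lifts to an equivariant map $\widetilde H^g\to Z^g$. Thus $\Pi$ lies in the image of $(Z^g)^{\chi,\mathrm{la}}$, which is a direct summand of some $C^{\mathrm{la}}(K_1,L)^r$.

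Algebraic functions with weights of the parity of $w$ are dense in $C^{\mathrm{la}}(K_1,L)$. To see this, use Mahler expansions and the embedding of $K_1$ in the adjoint group, and multiply by an invertible matrix coefficient if $w$ is odd. The operator $Q$ has dense image, because the distribution algebra of $K_1$ is a domain [ST, §4]. So algebraic functions of generic weight already span a dense subspace.

Let $\Pi'$ be the closed span in $\widetilde H^{g,\mathrm{la}}$ of the images of $H^g(Y_K,V^\vee)\otimes V$, for $V$ algebraic of generic weight. We have shown that $\Pi\subseteq\Pi'$.

*Step 2: classical vectors.* Generic weights are not parallel, so these cohomology groups are cuspidal. As $\Gamma$-modules they are sums of representations $\bigotimes_\sigma\rho_{\pi,\sigma}$, with $\pi$ cuspidal automorphic [BL, Ne]. On such a summand the Sen operator equals both $\sum\eta_\sigma$ and $\sum s_\sigma$, up to constants. The constants agree, as one sees from the eigenvalues. Since $\eta_\sigma^2=s_\sigma^2=(k'_\sigma-1)^2/4$ and the weight is generic, $\eta_\sigma$ and $s_\sigma$ are the same polynomial in the Sen operator. Hence they coincide there.

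*Step 3: interpolation.* Let $\mathbf T$ be the completed integral Hecke algebra of the closure of $\Pi'$ in $\widetilde H^g$. It carries a two-dimensional determinant interpolating the $\rho_\pi$, and it is therefore noetherian [Ch]. Let $\mathfrak X$ be its rigid generic fibre.

The ring $\mathcal O(\mathfrak X)$ acts continuously on $\Pi'$. Indeed, on the dual of the unit ball of that closure, a power of the radical of $\mathbf T$ acts by matrices with entries in the radical of the Iwasawa algebra. These have norm bounded by a constant less than $1$ in each Banach completion of the distribution algebra.

The Cayley–Hamilton algebra of the determinant is finite over $\mathbf T$ [WE, §3]. Sen's theory for Banach algebras [Se] interpolates the $s_\sigma$ in its base change to $\mathcal O(\mathfrak X)\widehat\otimes C$. So the trace of any word in $s_\sigma$ and $\Gamma$ is an element of $\mathcal O(\mathfrak X)\widehat\otimes C$.

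Now consider a noncommutative polynomial in the $\eta_\sigma$ and in elements of $\Gamma$, with coefficients in $\mathcal O(\mathfrak X)\widehat\otimes C$. Steps 1 and 2 give the following principle.

> If the polynomial vanishes on every $\bigotimes_\sigma\rho_{\pi,\sigma}\otimes C$ when $\eta_\sigma$ is replaced by $s_\sigma$, then it vanishes on $\Pi\widehat\otimes C$.

On $\Pi\widehat\otimes C$ the coefficients act through their values at $\rho$. Apply the principle to $\eta_\sigma^2-\frac12\mathrm{tr}(s_\sigma^2)$, and to the trace of the Sen operator minus its constant value on the $\rho_{\pi,\sigma}$. This gives the stated Hodge–Tate weights.

*Step 4: the tensor factors.* At $\rho$, the operator $s_\sigma$ has distinct eigenvalues. By strong irreducibility, some conjugate $s'_\sigma=\gamma_\sigma s_\sigma\gamma_\sigma^{-1}$ with $\gamma_\sigma\in\Gamma$ shares no eigenvector with it. Then
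$$(b_0,b_1,b_2,b_3)=(1,s_\sigma,s'_\sigma,s_\sigma s'_\sigma)$$
is a basis of $\mathrm{End}(\rho_\sigma)\otimes C$. So the function $\delta_\sigma=\det(\mathrm{tr}(b_ib_j))$ is nonzero at $\rho$.

For $\gamma\in\Gamma$, Cramer's rule gives polynomials $r_i(\gamma)$ in traces of words such that $\delta_\sigma\gamma=\sum r_i(\gamma)b_i$ in every two-dimensional representation. Let $[\gamma]_\sigma$ be the right side with $s_\sigma$ replaced by $\eta_\sigma$. By the principle, on $\Pi\widehat\otimes C$ these operators commute for different $\sigma$, and
$$[\gamma]_\sigma[\gamma']_\sigma=\delta_\sigma[\gamma\gamma']_\sigma,\qquad\prod_\sigma[\gamma]_\sigma=\Bigl(\prod_\sigma\delta_\sigma\Bigr)\gamma.$$

Let $\phi_\sigma$ be the linear map on $\mathrm{End}(\rho_\sigma)\otimes C$ that sends each $b_i$ to the corresponding word in $\eta_\sigma$. Then $[\gamma]_\sigma=\delta_\sigma\phi_\sigma(\rho_\sigma(\gamma))$. So the $\phi_\sigma$ are commuting algebra homomorphisms, and $\gamma$ acts as $\prod_\sigma\phi_\sigma(\rho_\sigma(\gamma))$.

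Let $\kappa\in\mathrm{Gal}_L$ act on the coefficients $C$ only. It transforms both $s_\sigma$ and $\eta_\sigma$ by conjugation under $\kappa^{-1}\in\Gamma$. Hence it commutes with $\phi_\sigma$, and $\phi_\sigma$ descends to $L$. The $\phi_\sigma$ are built from $\Gamma$ and the $\eta_\sigma$, so they are compatible with change of level and commute with $\mathrm{GL}_2(F_{\mathsf S})$. Morita equivalence finishes the proof. ∎

## 4. Overconvergent Forms as Highest Weight Vectors

### 4.1. Eigensheaves

Let $\mathcal A\subset\mathcal O^{\mathrm{la}}$ be the subsheaf killed by $\mathfrak b^0$. It contains the functions of finite level and the functions on $\mathcal F\ell$. For a weight $k'$ and $j\in\mathbb Z^\Sigma$, put
$$\mathcal F_{k'}(j)=\omega^{k'}\otimes\mathcal A\otimes\mathcal O(j),\qquad\mathcal F_{k'}=\mathcal F_{k'}(-k').$$
By (2.1), $\mathcal F_{k'}$ is the horizontal eigensheaf of $\mathcal O^{\mathrm{la}}$ on which $\eta_\sigma=(1-k'_\sigma)/2$ and the centre acts as prescribed by $w$.

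We recall the local structure of these sheaves; see [Pa1, §4.3] for modular curves and [RC, Ji2] in general. Near a point, choose as coordinates $y_i$:

* the $z_\sigma$, or $1/z_\sigma$ if $z_\sigma=\infty$ at the point;
* logarithms of the units that compare, through (2.1), local generators of weight $2$ at each $\sigma$;
* coordinates on the space of connected components of the tower.

They are dual to a basis of $(\mathcal O^{\mathrm{la}}\otimes\mathrm{Lie}\,\overline K_p)/\mathfrak n^0$. By Taylor's formula, each germ of $\mathcal O^{\mathrm{la}}$ is a unique convergent power series in the $y_i-y_i^\circ$, with coefficients of finite level. Here $y_i^\circ$ is any sufficiently good finite level approximation to $y_i$. One may take $y_i^\circ=0$ if $y_i$ vanishes at the point. Germs of $\mathcal A$ are the series in the first group of variables.

Termwise integration preserves convergence. In particular, the Koszul complex of the horizontal action on $\mathcal O^{\mathrm{la}}$ resolves $\mathcal F_{k'}$. By Proposition 3.2,
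$$H^i(\mathcal F_{k'})\text{ is negligible for }i<g.\tag{4.1}$$
For the same reason, the eigenspace decomposition of $\Pi\widehat\otimes C$ under the $\eta_\sigma$ is
$$\Pi\widehat\otimes C=\bigoplus_{J\subseteq\Sigma}H_J,\qquad H_J=H^g(\mathcal F_{s_Jk})[\mathfrak m].\tag{4.2}$$

The operator $\Theta_\sigma$ extends $\mathcal O_{\mathcal F\ell}$-linearly to these sheaves [Pa2, Ji2]. For $\sigma\in J$ we put
$$N_\sigma=\Theta_\sigma\circ(\partial/\partial z_\sigma)^{k_\sigma-1}:\mathcal F_{s_Jk}\longrightarrow\mathcal F_{s_{J-\{\sigma\}}k}.$$
Finally, put $c_\sigma=(u_\sigma^-)^{k_\sigma-1}$.

**Proposition 4.2.** *For each $J\subseteq\Sigma$ there is a bijection $v$ from $M^\dagger_{s_Jk}[\mathfrak m]$ onto the space of $\mathfrak n$-invariant vectors of weight $s_Jk-2$ in $H_J$. It is $P$-equivariant up to an algebraic character of the torus at $p$. Moreover:*

1. *A form $f\in M_k^\dagger[\mathfrak m]$ is $I$-classical if and only if $c_\tau v(f)=0$ for all $\tau\in I$. Its $\mathfrak m$-torsion extension is then unique.*
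2. *There is a constant $a\neq0$ such that $N_Jv(f')=a\,c_Jv(\Theta_Jf')$ for all $f'\in M^\dagger_{s_Jk}[\mathfrak m]$.*

*Proof.* Put $k'=s_Jk$ and $j=-k'$, so that no $j_\sigma$ equals $-1$.

*Construction of $v$.* For $A\subseteq\Sigma$, let $\mathcal P_A$ be the sheaf of sections of $\mathcal F_{k'}$ with poles along all the $z_\sigma=\infty$, modulo those that are regular along $z_\sigma=\infty$ for some $\sigma\in A$. It is supported on $X_{\Sigma-A}$. By §4.1, the $\mathcal P_A$, placed in degree $\#A$, form a $\mathfrak g$-equivariant resolution $\mathcal P^\bullet$ of $\mathcal F_{k'}$. Its last term is
$$\mathcal P_\Sigma=\bigoplus_{n_\sigma>j_\sigma}\omega^{k'}|_{X_\emptyset}\cdot z^n.$$
Let $v(f')\in H^g(\mathcal F_{k'})$ be the class of $f'\prod_\sigma z_\sigma^{j_\sigma+1}$. This has the stated equivariance.

*Proof of (2).* For $\sigma\in J$ we have $j_\sigma+1=k_\sigma-1$. So $N_Jv(f')$ is a nonzero multiple of the class of
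$$(\Theta_Jf')\prod_{\sigma\notin J}z_\sigma^{1-k_\sigma}.$$
By (2.2), so is $c_Jv(\Theta_Jf')$.

*Computation of $\mathfrak n$-cohomology.* For $I\subseteq\Sigma$, let $\omega_I$ be the extension by zero of the restriction of $\omega^{k'}$ to the cell $\{x\in X_I:z_\sigma\neq\infty\text{ for }\sigma\in I\}$. It has a resolution by the sheaves $\omega^{k'}|_{X_{I'}}$ for $I'\subseteq I$. Suppose that $I=\emptyset$ or $k'=k$. Multiplication by $\prod_{\sigma\notin I}z_\sigma^{j_\sigma+1}$ maps $\omega^{k'}|_{X_{I'}}$ to the $\mathfrak n$-invariants of $\mathcal P_{\Sigma-I'}$. This defines
$$\beta_I:\omega_I[\#I-g]\longrightarrow R\Gamma(\mathfrak n,\mathcal F_{k'}).$$
We claim that $\beta_I$ is an isomorphism onto the generalized eigenspace where $h_\sigma=j_\sigma$ for $\sigma\in I$ and $h_\sigma=-j_\sigma-2$ for $\sigma\notin I$.

This can be checked on stalks, termwise and one variable at a time.

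* Where $z\neq\infty$, the operator $u^+$ is surjective. Its kernel consists of the constants, which have weight $j$.
* Where $z=\infty$, sections are series $\sum_{n\leq j}a_nz^n$. If $j\leq-2$, then $H^0=0$, and $H^1$ is spanned by $z^j$, with weight $-j-2$.
* Where $z=\infty$ and $j\geq0$, there are two further classes, namely $1\in H^0$ and $z^{-1}\in H^1$. Both have weight $j$.

The connecting map sends the polar part $z^{j+1}$ to $(j+1)z^j$. Since $j\neq-j-2$, the claim follows.

Now take cohomology and use (4.1). We find that
$$H^i(\omega_I)\text{ is negligible for }i<\#I,\tag{4.3}$$
and that, modulo negligible modules, $\beta_I$ identifies $H^{\#I}(\omega_I)$ with the corresponding weight space of $H^g(\mathcal F_{k'})^{\mathfrak n}$. The case $I=\emptyset$ shows that $v$ is bijective.

*Proof of (1).* Take $k'=k$. Let $\partial_\tau$ be the connecting map of
$$0\to\omega_{\{\tau\}}\to\omega^k|_{X_{\{\tau\}}}\to\omega^k|_{X_\emptyset}\to0.$$
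By construction, $\beta_{\{\tau\}}(\partial_\tau f)$ is, up to sign, the class of $f\prod_{\sigma\neq\tau}z_\sigma^{1-k_\sigma}$. This is a nonzero multiple of $c_\tau v(f)$. Hence $\partial_\tau f=0$ if and only if $c_\tau v(f)=0$.

Finally, filter $\omega^k|_{X_I}$ by the sheaves $\omega_{I'}$ with $I'\subseteq I$. By (4.3), the resulting spectral sequence identifies $H^0(\omega^k|_{X_I})$ with $\bigcap_{\tau\in I}\ker\partial_\tau$, modulo negligible modules. This proves (1). ∎

## 5. Computation of the Fontaine Operator

For a Hodge–Tate representation $V$, Fontaine [Fo] defines a filtered space $D_{\mathrm{pdR}}(V)$ with a nilpotent operator $\nu$. Its graded pieces are the Hodge–Tate components of $V$. The construction is compatible with tensor products, and $\nu=0$ exactly when $V$ is de Rham.

The next theorem is stated in [Ji4] over $L(\mu_{p^\infty})$. We extend scalars to $C$. We also identify sheaves on $X$ with their direct images on the corresponding space over $L$. Both operations are exact.

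**Theorem 5.1** (Jiang [Ji4, Theorem 1.3 and the two isomorphisms preceding it]). *There is a filtered sheaf $\mathcal E$, with the infinitesimal character of weight $(k,w)$ and an operator $\nu$, that has the following properties.*

1. *$H^g(\mathcal E)$ is $D_{\mathrm{pdR}}$ of the subspace of $\widetilde H^{g,\mathrm{la}}$ with this infinitesimal character. This is compatible with $\nu$, the filtration and the Hodge–Tate decomposition.*
2. *There are subsheaves $\mathrm{Fil}_\sigma\subset\mathcal E$ forming a multi-filtration with graded pieces $\mathrm{gr}^J=\mathcal F_{s_Jk}$. The subsheaf $\mathrm{Fil}_\sigma$ is made of the pieces with $\sigma\notin J$. In the filtration of (1), $\mathrm{gr}^J$ has degree $d(J)=\sum_{\sigma\notin J}(k_\sigma-1)$, up to a common shift.*
3. *One has $\nu=\sum\nu_\sigma$ for commuting operators $\nu_\sigma$ that factor as $\mathcal E/\mathrm{Fil}_\sigma\to\mathrm{Fil}_\sigma$. On graded pieces, $\nu_\sigma$ induces a nonzero multiple of $N_\sigma$.*

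These objects are $G(\mathbb A_f)$-equivariant by construction. We use (1) only on $\mathfrak m$-torsion. By (4.1), every sheaf made of pieces $\mathrm{gr}^J$ has negligible cohomology below degree $g$. So $H^g$ is left exact on such sheaves, modulo negligible modules.

A vector is called *$\sigma$-algebraic* if it is killed by the annihilator of $\mathrm{Sym}^{k_\sigma-2}$ in the enveloping algebra of the $\sigma$-th copy of $\mathfrak{sl}_2$.

**Lemma 5.2.** *The operator $\nu_\sigma$ kills the $\sigma$-algebraic vectors of $H^g(\mathcal E)[\mathfrak m]$.*

*Proof.* Put $n=k_\sigma-2$. Let $\Psi$ be the wall-crossing functor at $\sigma$: tensor with $\mathrm{Sym}^{n+1}$, project to the singular infinitesimal character, tensor again, and project back. It is exact and commutes with cohomology.

For a module $M$ with the infinitesimal character of $\mathrm{Sym}^n$, there are adjunction maps
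$$M\xrightarrow{\ \alpha\ }\Psi M\xrightarrow{\ \alpha'\ }M.$$
Their composite is a natural endomorphism of the identity functor, hence a scalar. Since $\Psi\,\mathrm{Sym}^n=0$, this scalar is zero, and $\alpha$ kills $\sigma$-algebraic vectors.

Write $\mathcal F(j)$ for one of the sheaves of §4.1, displaying only the twist at $\sigma$. The standard filtration of $\mathrm{Sym}^{n+1}\otimes\mathcal O_{\mathbb P^1}$ shows that $\mathcal F(n)$ and $\mathcal F(-n-2)$ both translate to $\mathcal F(-1)$. Their common image $\mathcal W$ under $\Psi$ is an extension
$$0\to\mathcal F(-n-2)\to\mathcal W\to\mathcal F(n)\to0.$$
The inclusion is $\alpha$ for $\mathcal F(-n-2)$, and the projection is $\alpha'$ for $\mathcal F(n)$. So $\alpha$ for $\mathcal F(n)$ is a nonzero equivariant differential operator along $\mathbb P^1$ with values in $\mathcal F(-n-2)$. It is thus a multiple of $(\partial/\partial z_\sigma)^{n+1}$, which is surjective by §4.1.

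The pieces of $\mathrm{Fil}_\sigma$ have twist $-n-2$, and those of $\mathcal E'=\mathcal E/\mathrm{Fil}_\sigma$ have twist $n$. Hence $\alpha$ is injective on $\mathrm{Fil}_\sigma$, and the complex $\mathcal E'\to\Psi\mathcal E'\to\mathcal E'\to0$ is exact.

By naturality, $\nu_\sigma:\mathcal E'\to\mathrm{Fil}_\sigma$ kills $\ker\alpha$. So it factors through $\mathcal Q=\alpha(\mathcal E')$. Since $\Psi\mathcal E'/\mathcal Q=\mathcal E'$, the map $H^g(\mathcal Q)\to\Psi H^g(\mathcal E')$ has negligible kernel. A $\sigma$-algebraic class dies in the target. If it is also $\mathfrak m$-torsion, it therefore dies in $H^g(\mathcal Q)$. ∎

### 5.3. Proof of Theorems 1 and 2

Put $M=M^\dagger_k[\mathfrak m]\neq0$. By Proposition 4.2 we have $\Pi\neq0$, so Proposition 3.4 applies.

Let $J_0$ be the set of $\sigma$ such that $\rho$ is not $\sigma$-de Rham. Let $J$ be any subset that is maximal with the property that $c_J\circ v\neq0$ on $M$. Such subsets exist, since $v\neq0$.

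*Step 1: the map $c_J\circ v$ is injective, and $M=\Theta_J(M^\dagger_{s_Jk}[\mathfrak m])$.*

By Proposition 3.4, $H_\emptyset$ and $H_J$ are each the tensor product of $\Pi_0\widehat\otimes C$ with a line in $\bigotimes\rho_\sigma\otimes C$. An isomorphism of these lines gives an isomorphism $\iota:H_\emptyset\to H_J$ that commutes with $\mathfrak g$ and $P$.

For $f\in M$, the vector $\iota c_Jv(f)$ is $\mathfrak n$-invariant of weight $s_Jk-2$. By Proposition 4.2, there is a unique $f'\in M^\dagger_{s_Jk}[\mathfrak m]$ with
$$v(f')=\iota\,c_Jv(f).\tag{5.1}$$
Put $e(f)=\Theta_Jf'$. By Lemma 2.3(1), $e$ is a nonzero endomorphism of $M$. It commutes with $P$ up to an algebraic character, and this character is trivial because $M$ is smooth. By Lemma 2.3(2), $e$ is a nonzero scalar. Both assertions follow.

*Step 2: $\#J=\#J_0$.*

Let $W\subseteq\Pi$ be the subspace of vectors that are $\sigma$-algebraic for all $\sigma\notin J$. It has the form $(\bigotimes\rho_\sigma)\otimes W_0$. By Theorem 5.1(1), we have a subspace
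$$D=\Bigl(\bigotimes_\sigma D_{\mathrm{pdR}}(\rho_\sigma)\Bigr)\widehat\otimes W_0\ \subseteq\ H^g(\mathcal E)[\mathfrak m].$$
Let $n_\sigma$ be the Fontaine operator of $\rho_\sigma$. On $D$, the definition of $J_0$ and Lemma 5.2 give
$$\sum_{\sigma\in J_0}n_\sigma=\nu=\sum_{\sigma\in J}\nu_\sigma.\tag{5.2}$$
Each side is a sum of commuting operators of square zero. The right side shows that $\nu^{\#J+1}=0$ and $\nu^{\#J}=(\#J)!\,\nu_J$ on $D$.

We claim that $\nu_J\neq0$ on $D$. Take $0\neq f\in M$ and define $f'$ by (5.1). For $\sigma\notin J$, maximality gives $c_\sigma c_Jv(f)=0$. So the highest weight vector $v(f')$ is $\sigma$-algebraic, and it lies in $W\widehat\otimes C$. Lift it to an element $x$ of filtration degree $d(J)$ in $D$.

The map $\nu_J$ factors through $\mathcal E/\sum_{\sigma\in J}\mathrm{Fil}_\sigma$. The pieces of this quotient are the $\mathrm{gr}^{J'}$ with $J'\supseteq J$, and only $\mathrm{gr}^J$ has degree at least $d(J)$. So the image of $x$ is the class $v(f')\in H^g(\mathrm{gr}^J)$. By Theorem 5.1(3) and Proposition 4.2(2), $\nu_Jx$ is a nonzero multiple of
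$$c_Jv(\Theta_Jf')=c_Jv(e(f))\in H_\emptyset\subseteq H^g(\mathcal E).$$
This is nonzero by Step 1, which proves the claim.

In particular $W_0\neq0$. The left side of (5.2) then shows that the last nonzero power of $\nu$ on $D$ is $\nu^{\#J_0}=(\#J_0)!\,n_{J_0}$. Hence $\#J=\#J_0$, and
$$n_{J_0}=\nu_J\quad\text{on }D.\tag{5.3}$$

*Step 3: $J=J_0$.*

The image of $n_{J_0}$ contains a pure tensor $y$ whose factors lie in the one-dimensional filtration step for $\sigma\in J_0$, and outside it for $\sigma\notin J_0$. The leading term of $y$ is a nonzero element of $H_{\Sigma-J_0}$.

Suppose that $\sigma\in J\setminus J_0$. Then $\mathrm{gr}^{\Sigma-J_0}$ is a piece of $\mathcal E/\mathrm{Fil}_\sigma$. By left exactness, $y$ has nonzero image in $H^g(\mathcal E/\mathrm{Fil}_\sigma)$. But by (5.3), $y$ lies in the image of $\nu_\sigma$, so that image is zero. This contradiction shows that $J\subseteq J_0$, and hence $J=J_0$.

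*Conclusion.* Theorem 2 follows from Step 1 and Lemma 2.3(1).

If $\tau\in J_0$, then $c_\tau\circ v$ is injective, because $c_{J_0}\circ v$ is. If $\tau\notin J_0$, then $c_\tau\circ v=0$, since otherwise $\tau$ would belong to some maximal $J$. Theorem 1 now follows from Proposition 4.2(1). ∎

### 5.4. Proof of Corollary 3

Write $f=\Theta_{J_0}f'$. Since $\Theta_{J_0}$ is injective and equivariant, $U_{\mathfrak p}f'=\lambda_{\mathfrak p}f'$.

In weight $(k',w)$, the operator $\prod_{\sigma\in\Sigma_{\mathfrak p}}\sigma(\varpi_{\mathfrak p})^{-(w-k'_\sigma)/2}\,U_{\mathfrak p}$ does not increase the supremum norm of $q$-expansions. Taking $k'=s_{J_0}k$ gives, as in [TX, §3],
$$e_{\mathfrak p}\,\mathrm{val}_p(\lambda_{\mathfrak p})\geq\sum_{\sigma\in\Sigma_{\mathfrak p}}\frac{w-k_\sigma}{2}+\sum_{\sigma\in J_0\cap\Sigma_{\mathfrak p}}(k_\sigma-1).$$
The hypothesis therefore forces $\tau\notin J_0$, and Theorem 1 applies. ∎

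### 5.5. Comparison with Breuil's definition

Suppose that $p$ is unramified, that $f$ has Iwahori level, and that $f$ is an eigenform for all $U_{\mathfrak p}$ with nonzero eigenvalues. Let $H\subset A[p]$ be the level subgroup. Breuil's condition [Br, Hs] is that $f$ extends to a strict neighbourhood of the locus where $\deg_\sigma H=1$ for all $\sigma\notin I$. We check that our condition implies his.

The unique extension of $f$ to $X_I$ is $B(\mathbb Z_p)$-invariant and is a $U_{\mathfrak p}$-eigenform. The operator $U_{\mathfrak p}$ lowers the level at $\mathfrak p$ down to the Iwahori level. It acts on the coordinates above $\mathfrak p$ by $z_\sigma\mapsto(z_\sigma+\sigma(b))/p$. So $f$ extends, at Iwahori level, near any quasi-compact set on which $z_\sigma\notin\sigma(\mathcal O_{\mathfrak p})$ for all $\sigma\notin I$. For $I=\Sigma$, this is the conclusion of [TX].

It remains to see that $\deg_\sigma H=1$ implies $z_\sigma\notin\sigma(\mathcal O_{\mathfrak p})$. The Raynaud scheme $Q=A[\mathfrak p]/H[\mathfrak p]$ has $\deg_\sigma Q=0$. By Raynaud's equations, the coordinates of a nonzero point of $Q$ have valuation less than $1/(p-1)\leq1$. The $\sigma$-component of its Hodge–Tate period is a unit times one of these coordinates, in $\omega_{Q^\vee,\sigma}\cong\mathcal O_C/p$. It is therefore nonzero. Thus no vector of the Tate module that reduces outside $H$ lies on the line $z_\sigma$, as required.

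We do not claim that Breuil's condition implies ours.

## References

* [BCGP] G. Boxer, F. Calegari, T. Gee, V. Pilloni, *Modularity theorems for abelian surfaces*, arXiv:2502.20645.
* [Bi] S. Bijakowski, *Classicité de formes modulaires de Hilbert*, Astérisque 382 (2016).
* [BL] J.-L. Brylinski, J.-P. Labesse, *Cohomologie d'intersection et fonctions L de certaines variétés de Shimura*, Ann. Sci. ÉNS 17 (1984).
* [BP] G. Boxer, V. Pilloni, *Higher Coleman theory*, arXiv:2110.10251.
* [Br] C. Breuil, *Conjectures de classicité sur les formes de Hilbert surconvergentes de pente finie*, note, March 2010.
* [Ch] G. Chenevier, *The p-adic analytic space of pseudocharacters of a profinite group and pseudorepresentations over arbitrary rings*, LMS Lecture Notes 414 (2014).
* [Co] R. Coleman, *Classical and overconvergent modular forms*, Invent. Math. 124 (1996).
* [CT] A. Caraiani, M. Tamiozzo, *On the étale cohomology of Hilbert modular varieties with torsion coefficients*, Compos. Math. 159 (2023).
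* [DH] M. Dimitrov, C.-Y. Hsu, *Eigenvariety for partially classical Hilbert modular forms*, arXiv:2403.09784.
* [Di] Y. Ding, *$\mathcal L$-invariants, partially de Rham families and local-global compatibility*, arXiv:1508.07420.
* [DP] P. Deligne, G. Pappas, *Singularités des espaces de modules de Hilbert, en les caractéristiques divisant le discriminant*, Compos. Math. 90 (1994).
* [Em] M. Emerton, *On the interpolation of systems of eigenvalues attached to automorphic Hecke eigenforms*, Invent. Math. 164 (2006).
* [Fo] J.-M. Fontaine, *Arithmétique des représentations galoisiennes p-adiques*, Astérisque 295 (2004).
* [Ho] S. Howe, *Overconvergent modular forms are highest-weight vectors in the Hodge–Tate weight zero part of completed cohomology*, Forum Math. Sigma 9 (2021).
* [Hs] C.-Y. Hsu, *Partial classicality of Hilbert modular forms*, arXiv:2109.00470.
* [Ji1] Y. Jiang, *Theta operator equals Fontaine operator on modular curves*, preprint, 2023.
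* [Ji2] Y. Jiang, *Differential operators on locally analytic Shimura varieties*, arXiv:2604.09116.
* [Ji3] Y. Jiang, *Classicality for Hilbert modular forms*, arXiv:2605.18426.
* [Ji4] Y. Jiang, *Fontaine operators and Vinberg semigroups*, arXiv:2611.35340.
* [JP] Y. Jiang, L. Pan, *Plectic Lie algebra action on Hilbert modular varieties*, arXiv:2609.34465.
* [Ki] M. Kisin, *Overconvergent modular forms and the Fontaine–Mazur conjecture*, Invent. Math. 153 (2003).
* [Ne] J. Nekovář, *Eichler–Shimura relations and semisimplicity of étale cohomology of quaternionic Shimura varieties*, Ann. Sci. ÉNS 51 (2018).
* [Pa1] L. Pan, *On locally analytic vectors of the completed cohomology of modular curves*, Forum Math. Pi 10 (2022).
* [Pa2] L. Pan, *On locally analytic vectors of the completed cohomology of modular curves II*, arXiv:2209.06366.
* [Pa3] L. Pan, *Completed cohomology of Hilbert modular varieties below middle degree*, arXiv:2609.27310.
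* [RC] J. E. Rodríguez Camargo, *Locally analytic completed cohomology*, arXiv:2209.01057.
* [Se] S. Sen, *An infinite dimensional Hodge–Tate theory*, Bull. Soc. Math. France 121 (1993).
* [ST] P. Schneider, J. Teitelbaum, *Algebras of p-adic distributions and admissible representations*, Invent. Math. 153 (2003).
* [TX] Y. Tian, L. Xiao, *p-adic cohomology and classicality of overconvergent Hilbert modular forms*, Astérisque 382 (2016); arXiv:1308.0779.
* [WE] C. Wang-Erickson, *Algebraic families of Galois representations and moduli spaces*, Math. Ann. 371 (2018).
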